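\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintr}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\NN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title[Virtually contact three-manifolds]
{Closed characteristics on virtually contact three-manifolds}
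\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every virtually contact structure on a closed $3$-manifold has a closed characteristic, and infinitely many if the manifold is hyperbolic. This answers a question of Paternain in dimension three. For the proof we embed a finite cover into a near-symplectic $4$-manifold and stretch holomorphic curves of bounded topology along it. In all dimensions we remove the $C^3$-bound from the existence theorem of Bae, Wiegand and Zehmisch.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction\label{sec:intro}}

The Weinstein conjecture predicts a periodic orbit for every Reeb flow on a closed manifold. In dimension three Hofer \cite{hof93} proved it for overtwisted contact structures and for manifolds with $\pi_2\neq0$, and Taubes \cite{tau07} proved it in general. Hutchings--Taubes \cite{ht09} extended it to stable Hamiltonian structures on $3$-manifolds other than torus bundles. In higher dimensions the conjecture is open, cf.\ \cite{hut26}.

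Energy levels of magnetic systems are often of contact type only after passing to a covering. This led Cieliebak--Frauenfelder--Paternain \cite{cfp10} to the following notion. Let $\omega$ be an odd-symplectic form on a closed connected manifold $M$ of dimension $2n-1\geq3$, i.e.\ a closed $2$-form with $1$-dimensional kernel. The compact leaves of $\ker\omega$ are the {\bf closed characteristics}. One calls $(M,\omega)$ {\bf virtually contact} if on some connected covering $\pi\co M'\ra M$ there is a primitive $\alpha$ of $\pi^*\omega$ such that
\begin{equation}\label{eq:vc}\tag{VC}
 \sup_{M'}|\alpha|<\infty
 \qquad\text{and}\qquad
 |\alpha(v)|\geq c|v|\quad\text{for all }v\in\ker\rmd\alpha\,.
\end{equation}
Here $c>0$, and the norms come from a metric on $M$.

Paternain asked whether there is always a closed characteristic, see \cite{bwz}. Bae--Wiegand--Zehmisch \cite[Theorem 1.1]{bwz} gave a positive answer under two extra hypotheses. The first is that $\alpha$ is $C^3$-bounded. The second is one of five conditions on $(M',\ker\alpha)$. In dimension three it must be overtwisted or have $\pi_2M'\neq0$. In higher dimensions it must contain a Legendrian open book with boundary, or contain a subcritical handle with suitably essential belt sphere, or be a non-trivial covering connected sum. In dimension three we need neither hypothesis.

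\begin{thmintr}\label{thm:main}
Every closed virtually contact $3$-manifold $(M,\omega)$ has a closed characteristic. Moreover:
\begin{enumerate}
\item If $M$ is not aspherical, there is a contractible closed characteristic.
\item If $M$ is aspherical and $\pi_1M$ is not virtually solvable, there is a non-contractible closed characteristic.
\item If $M$ is hyperbolic, there are infinitely many non-contractible closed characteristics.
\end{enumerate}
\end{thmintr}

As in \cite{bwz}, a closed characteristic is called contractible if one of its iterates is null-homotopic. The proof is given in Section \ref{subsec:proofmain}. In particular, every virtually contact energy level of a magnetic system on a closed surface carries a periodic solution.

Neither half of \eqref{eq:vc} can be omitted. An irrational linear flow on $T^3$ has a primitive on $\R^3$ that satisfies the lower bound, and the horocycle flow of a closed hyperbolic surface has a bounded primitive. Both flows are aperiodic. No non-degeneracy is assumed in (3). For Reeb flows, infinitely many orbits were known there if the form is non-degenerate \cite{cdr23} or the first Chern class is torsion \cite{cghhl}.

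Parts (2) and (3) follow from a statement about the homology classes of closed characteristics. If $M$ is orientable, then $\alpha$ orients $\ker\omega$ and $M$, and the oriented line field determines a spin$^c$ structure $\fs(\omega)$. Likewise, a co-oriented foliation $\FF$ has a spin$^c$ structure $\fs(\FF)$.

\begin{thmintr}\label{thm:homology}
Let $(M,\omega)$ be a closed orientable aspherical virtually contact $3$-manifold, and let $\FF$ be a smooth co-oriented taut foliation of $M$. Then the Poincar\'e dual of $\fs(\FF)-\fs(\omega)$ lies in the subgroup of $H_1(M;\Z)$ generated by the closed characteristics.
\end{thmintr}

We prove this in Section \ref{subsec:period}. In dimension at least five Paternain's question contains the Weinstein conjecture, and we do not settle it. There we remove the first hypothesis of \cite{bwz}.

\begin{thmintr}\label{thm:smooth}
Let $(M,\omega)$ be closed and virtually contact, of any dimension, with primitive $\alpha$ on $M'$. Then there is a primitive $\beta$ on $M'$ that satisfies \eqref{eq:vc} and is $C^k$-bounded for all $k$, and there is a diffeomorphism $\psi$ of $M'$, isotopic to the identity, with $\psi^*\beta=\alpha$. Consequently, \cite[Theorem 1.1]{bwz} holds without the $C^3$-bound.
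\end{thmintr}

This is shown by a mollifier argument in Section \ref{subsec:mollify}.

The curves in \cite{bwz} are discs, which lift to the covering. Taubes's proof of the Weinstein conjecture, on the other hand, is global on a closed manifold and uses a contact form there. We therefore proceed in three steps, and only the last one uses $\alpha$.

In Section \ref{sec:closing} we realise an arbitrary odd-symplectic form on $M$ as the restriction of a near-symplectic form on a closed $4$-manifold with non-zero Seiberg--Witten invariant. The manifold is obtained from $\FF$ as in the work of Kronheimer--Mrowka \cite{km04}. The form is obtained by Runge approximation in the manner of Lax and Malgrange \cite{mal56}.

In Section \ref{sec:curves} we use Gerig's refinement \cite{ger20,ger22} of a theorem of Taubes \cite{tau99} to find holomorphic curves that cross $M$. We bound their topology independently of the almost complex structure near $M$.

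In Section \ref{sec:neck} we stretch the neck along $M$. Chen \cite{chen00} did this with Taubes's curves for contact type hypersurfaces in closed symplectic $4$-manifolds. Fish--Hofer \cite{fh23} and Prasad \cite{pra21} stretched along general hypersurfaces to find invariant sets and measures. In our situation the topological bound produces annuli of bounded area between closed characteristics on nearby levels. Along an annulus the form $\alpha$ bounds the period in terms of the action, as in \cite{cfp10}.


\section{Smoothing the primitive\label{sec:smooth}}

In this section we show that bounds on the derivatives of $\alpha$ can always be arranged. This also reduces the case of an amenable fundamental group to the theorem of Taubes.

\subsection{Conventions\label{subsec:conv}}

Forms and vector fields on $M$ and their lifts are denoted by the same letter. Condition \eqref{eq:vc} survives pulling $\alpha$ back to the universal cover $\widetilde M$. Hence all finite covers of $(M,\omega)$ are virtually contact.

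If $M$ is an orientable $3$-manifold, we choose a unit vector field $R$ on $M$ that spans $\ker\omega$ and satisfies $\alpha(R)\geq c$ on $\widetilde M$. We also choose a $1$-form $\lambda$ on $M$ with $\lambda(R)=1$, and we orient $M$ by $\lambda\wedge\omega$.

\subsection{A mollifier argument\label{subsec:mollify}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:smooth}}]
Let $R'$ be the unit vector field on $M'$ that spans $\ker\rmd\alpha$ and has $\alpha(R')\geq c$. Cover $M$ by finitely many open sets, each relatively compact in a coordinate cube in which $\partial_z$ is a unit vector spanning $\ker\omega$. Choose a subordinate partition of unity, and on each cube a primitive of $\omega$. We may assume that all these data extend smoothly to the closed cubes. Lift them to $M'$ and denote the lifted sets, functions and primitives by $U_a$, $\rho_a$ and $\theta_a$.

On the cube around $U_a$ we have $R'=\pm\partial_z$ and $\alpha=\theta_a+\rmd f_a$, where the functions $f_a$ have a common Lipschitz constant. Let $f_a^\varepsilon$ be the convolution of $f_a$, in the given coordinates, with a non-negative mollifier of width $\varepsilon$. Then $|f_a^\varepsilon-f_a|=O(\varepsilon)$ on $U_a$. For fixed $\varepsilon$ all derivatives of $\rmd f_a^\varepsilon$ are bounded uniformly in $a$. Put
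\[
 F=\sum_a\rho_a(f_a^\varepsilon-f_a)
 \qquad\text{and}\qquad
 \beta=\alpha+\rmd F\,,
\]
so that
\[
 \beta=\sum_a\rho_a(\theta_a+\rmd f_a^\varepsilon)
 +\sum_a(f_a^\varepsilon-f_a)\,\rmd\rho_a\,.
\]
The first sum is $C^k$-bounded for all $k$. Since $\sum_a\rmd\rho_a=0$, the second sum equals $\sum_au_{ab}\,\rmd\rho_a$ on $U_b$, where
\[
 u_{ab}=(f_a^\varepsilon-f_a)-(f_b^\varepsilon-f_b)\,,
 \qquad
 \rmd u_{ab}=\rmd f_a^\varepsilon-\rmd f_b^\varepsilon+\theta_a-\theta_b\,.
\]
So it is $C^k$-bounded as well.

Convolution commutes with $\partial_z$. Hence $(\theta_a+\rmd f_a^\varepsilon)(R')$ differs from the convolution of $\alpha(R')$ by $O(\varepsilon)$. The second sum is $O(\varepsilon)$, too. Thus $\beta(R')\geq c/2$ for small $\varepsilon$.

The forms $\alpha_t=\alpha+t\,\rmd F$, $t\in[0,1]$, satisfy $\alpha_t(R')\geq c/2$. The vector field $X_t=-FR'/\alpha_t(R')$ is bounded, so its flow $\psi_t$ exists globally. From $L_{X_t}\alpha_t=-\rmd F$ we get $\psi_t^*\alpha_t=\alpha$. Take $\psi=\psi_1$.

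The hypotheses (1)--(4) and the conclusion of \cite[Theorem 1.1]{bwz} are invariant under $\psi$. In case (5) the form $\alpha$ descends to $M$ near the neck of the connected sum. We then use small cubes and put $f_a^\varepsilon=f_a$ for those near the neck. Then $\beta=\alpha$ near all lifted necks, so the connected sum structure is retained.
\end{proof}

\subsection{Amenable groups\label{subsec:amenable}}

\begin{lem}\label{lem:amenable}
If $(M,\omega)$ is a closed orientable virtually contact $3$-manifold and $\pi_1M$ is amenable, then $\omega$ is the differential of a contact form on $M$.
\end{lem}

\begin{proof}
Take $\beta$ on $\widetilde M$ as in Theorem \ref{thm:smooth}. Average its pull-backs over the sets of a F{\o}lner sequence in the deck group. The averages are primitives of $\omega$, are uniformly $C^k$-bounded for each $k$, and are at least $c/2$ on $R$. A subsequence converges in $C^\infty_{\mathrm{loc}}$, and the limit is invariant.
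\end{proof}


\section{A near-symplectic closing\label{sec:closing}}

In Sections \ref{sec:closing} and \ref{sec:curves}, $M$ is a closed connected oriented aspherical $3$-manifold with a smooth co-oriented taut foliation $\FF$. The form $\omega$ is any odd-symplectic form, and $\lambda\wedge\omega>0$. We embed the collar form $\omega+\rmd(t\lambda)$ into a closed $4$-manifold.

\subsection{Spin$^c$ structures\label{subsec:spinc}}

A nowhere vanishing $1$-form $\theta$ on $M$ determines a spin$^c$ structure $\fs(\theta)$, which depends only on the homotopy class of $\theta$. This defines $\fs(\FF)$, and $\fs(\omega)=\fs(\lambda)$. We use three standard facts.
\begin{itemize}
\item Up to sign, $\fs(\theta)-\fs(-\theta)$ is the Euler class of $\ker\theta$.
\item Up to sign, $\fs(\theta)-\fs(\theta')$ is Poincar\'e dual to the link along which $\theta$ and $\theta'$ point in opposite directions, if this link is cut out transversely.
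\item If $\sigma$ is closed and $\theta\wedge\sigma>0$, then $\sigma+\rmd(t\theta)$ is symplectic near $\{0\}\times M$, and its canonical spin$^c$ structure restricts to $\fs(\theta)$.
\end{itemize}

\subsection{A symplectic four-manifold\label{subsec:sympl}}

\begin{lem}\label{lem:xprime}
There is a closed connected symplectic $4$-manifold $X'$ that contains $M$ as a non-separating hypersurface, and a symplectic torus $T\subset X'\setminus M$ with trivial normal bundle, such that:
\begin{enumerate}
\item the canonical spin$^c$ structure of $X'$ restricts to $\fs(\FF)$;
\item $H_1(M;\Z)$ is generated by the intersections of $M$ with closed oriented surfaces in $X'\setminus T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\FF=\ker\theta$. By Eliashberg--Thurston \cite[Section 3.2]{et98} there is a closed $2$-form $\sigma$ with $\theta\wedge\sigma>0$ such that, after scaling $\theta$, the form $\sigma+\rmd(t\theta)$ makes $[-1,1]\times M$ a weak symplectic filling of contact structures on its two boundary components.

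Choose knots that generate $H_1(M;\Z)$. Attach Weinstein $2$-handles along Legendrian approximations of them on both sides, see \cite[Chapter 6]{gei08}. The cores yield the surfaces in (2).

Next take the plumbing of the disc cotangent bundles of $T^2$ and $S^2$, and join it to each of the two boundary components by a Weinstein $1$-handle. The result is a weak filling, so it embeds into a closed symplectic manifold $X'$ by \cite{eli04,etn04}. The hypersurface $M=\{0\}\times M$ does not separate $X'$.

The Lagrangian torus $T$ in the plumbing has trivial normal bundle. It meets a sphere once, so it is non-zero in real homology. By \cite[Lemma 1.6]{gom95} a small perturbation of the symplectic form makes $T$ symplectic.
\end{proof}

\subsection{Runge approximation\label{subsec:runge}}

Let $W$ be a connected oriented Riemannian $4$-manifold which outside a compact set is a flat product $[0,\infty)\times T^3$, with coordinate $s$ on the first factor. Consider the elliptic operator
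\[
 D=\rmd^*\oplus\rmd^-\co\Omega^1(W)\longrightarrow\Omega^0(W)\oplus\Omega^-(W)\,.
\]
If $D\eta=0$, then $\rmd\eta$ is self-dual. We say that a form has {\bf rate} $\delta$ if it is $O(\rme^{\delta s})$ together with each of its derivatives. Let $\HH$ be the space of solutions of $D\eta=0$ that have some finite rate.

\begin{lem}\label{lem:runge}
\begin{enumerate}
\item There is $\delta_0$ such that every smooth compactly supported section is of the form $D\eta$ with $\eta$ of rate $\delta_0$.
\item Let $K\subset W$ be compact with connected complement. Every solution of $D\eta=0$ near $K$ is a $C^1$-limit on $K$ of elements of $\HH$.
\item For every $x\in W$ the map $\HH\ra\Lambda^+_x$, $\eta\mapsto\rmd\eta(x)$, is onto.
\end{enumerate}
\end{lem}

\begin{proof}
Write $E^m_\delta$ for the space of sections $\eta$ such that $\rme^{-\delta s}\eta$ is of Sobolev class $W^{m,2}$. By \cite{lm85} the operator $D\co E^5_\delta\ra E^4_\delta$ is Fredholm for all $\delta$ outside a discrete set. We use only such $\delta$. If $\eta\in E^5_\delta$ and $D\eta$ is smooth with compact support, then $\eta$ has rate $\delta$ by the interior elliptic estimates.

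Suppose that a distribution $v$ is continuous on $E^4_\delta$ for arbitrarily large $\delta$, and that $D^*v=0$ outside a compact set $K$ with connected complement. We claim that $v$ is supported in $K$. Far out on the end, the Fourier coefficients of $v$ along $T^3$ solve linear differential equations in $s$ with constant coefficients. Tested against translates of any test function, they decay faster than every exponential. So they vanish. Since $DD^*$ is a Laplacian up to constant factors, unique continuation proves the claim.

The annihilators of the images of $D$ in $E^4_\delta$ are finite-dimensional and decrease with $\delta$. By the claim, with $K=\emptyset$, their intersection is zero. So $D$ is onto for all large $\delta$, which gives (1).

Now let $\mu$ be a distribution that is continuous for the $C^1$-norm on $K$ and annihilates $\HH$. For large $\delta$ there is a unique functional $v$ on $E^4_\delta$ with $\mu=v\circ D$. By uniqueness these functionals agree for different $\delta$. Thus $\mu=D^*v$, and $v$ is supported in $K$ by the claim. So $\mu$ annihilates every solution of $D\eta=0$ near $K$, and (2) follows from the Hahn--Banach theorem.

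If (3) fails, there is $0\neq\phi\in\Lambda^+_x$ such that $\mu(\eta)=\langle\rmd\eta(x),\phi\rangle$ annihilates $\HH$. Then $\mu=D^*v$ with $v$ supported in $\{x\}$. As $D^*$ is elliptic and $\mu$ has order one, $v$ has order zero. So $\mu(\eta)$ is a linear function of $D\eta(x)$ for all smooth $\eta$. But there is an $\eta$ with $D\eta(x)=0$ and $\rmd\eta(x)=\phi$, a contradiction.
\end{proof}

\subsection{Extending the collar\label{subsec:extend}}

A closed $2$-form on an oriented $4$-manifold is {\bf near-symplectic} if, for some metric, it is self-dual and transverse to the zero section of $\Lambda^+$. It is symplectic off its zero set, and the condition is local, see \cite[Definition 1.1 and Lemma 2.1]{per06}. Each zero circle is either untwisted or twisted; these are called even and odd in \cite{per06}.

\begin{prop}\label{prop:closing}
There is a closed connected oriented $4$-manifold $X$ with $b_2^+\geq2$ that contains a collar $V=(-3\varepsilon,3\varepsilon)\times M$, together with a near-symplectic form $\Omega$ and a spin$^c$ structure $\fs$ on $X$, such that:
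\begin{enumerate}
\item $\Omega=\omega+\rmd(t\lambda)$ near $\overline V$, this form is symplectic there, and all zero circles of $\Omega$ are untwisted;
\item $\fs$ is the canonical spin$^c$ structure of a symplectic form on $X$, and $\fs|_M=\fs(\FF)$;
\item the restriction $H^2(X;\R)\ra H^2(M;\R)$ is onto.
\end{enumerate}
\end{prop}

\begin{proof}
Take $X'$ and $T$ from Lemma \ref{lem:xprime}. By part (2) of that lemma there is a closed $2$-form $\Omega_1$ on $X'$ that vanishes near $T$ and equals the symplectic form $\Omega_0=\omega+\rmd(t\lambda)$ on a thin open collar $U$ of $M$. Let $K\subset U$ be a smaller closed collar.

Put $W=X'\setminus T$. Let $x,y\in\R/2\pi\Z$ be positive coordinates on $T$, and let $\rme^{-(s+\rmi z)}$ be a positive normal coordinate. This identifies the end of $W$ with $[0,\infty)\times T^3$, oriented by $\rmd s\wedge\rmd z\wedge\rmd x\wedge\rmd y$, and we may assume that $\Omega_1=0$ there. Choose a metric on $W$ that is the standard flat one on the end and makes $\Omega_0$ self-dual on $U$. Note that $W\setminus K$ is connected.

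{\bf Step 1: Approximation.}
Solve $D\eta_0=(0,-\Omega_1^-)$ by Lemma \ref{lem:runge}(1). Then $D\eta_0=0$ on $U$. By Lemma \ref{lem:runge}(2) we can subtract an element of $\HH$ to obtain a solution $\eta_1$ that is as $C^1$-small on $K$ as we wish. It has some rate $\delta\geq\delta_0$, and $\Omega_1+\rmd\eta_1$ is self-dual.

{\bf Step 2: A dominant mode.}
Choose an odd integer $p>\max(\delta,2)$. On the end consider
\[
 \beta_p=\rme^{ps}\big(\cos(pz)\,\rmd x-\sin(pz)\,\rmd y\big)\,.
\]
One checks that $D\beta_p=0$ and $|\rmd\beta_p|=\sqrt2\,p\,\rme^{ps}$. Cutting $\beta_p$ off near $s=0$ and correcting by Lemma \ref{lem:runge}(1) gives $\eta_2\in\HH$ such that $\eta_2-\beta_p$ has rate $\delta$.

Put $\eta=\eta_1+a\eta_2$, with $a>0$ so small that $\eta$ is still $C^1$-small on $K$. The remainder $\eta-a\beta_p$ has rate $\delta<p$. Hence, for $S$ large, the following two modifications of $\eta$ leave $\Omega_1+\rmd\eta$ non-degenerate on the regions concerned:
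\begin{itemize}
\item on $K$, multiply $\eta$ by a fixed cut-off function that vanishes near $M$ and equals $1$ near $\partial K$;
\item on $[S,S+1]\times T^3$, cut off the remainder, so that $\eta$ becomes $a\beta_p$ for $s\geq S+1$.
\end{itemize}

{\bf Step 3: Transversality.}
The non-degeneracy just stated is an open condition on $\eta$. By Lemma \ref{lem:runge}(3), the differentials of finitely many elements of $\HH$ span $\Lambda^+$ at each point of the compact set $\{s\leq S+1\}\subset W$. By Sard's theorem we may add a small linear combination of them to $\eta$ so that $\Omega_1+\rmd\eta$ is transverse to zero on that set. Now make the two modifications. The result is a near-symplectic form on $W$ that equals $\Omega_0$ near the closure of a collar $V\subset K$, and equals $a\,\rmd\beta_p$ for $s\geq S+1$.

{\bf Step 4: A cap.}
Let $\Sigma$ be the hyperelliptic curve $v^2=u^{p+2}-1$, which has genus $(p+1)/2\geq2$. The holomorphic $1$-form $\varphi=\rmd u/v$ has a single zero, of order $p-1$. Near the zero $\varphi=\rmd(w^p)$ in a suitable coordinate $w$. After scaling $\varphi$ the chart contains $\{|w|\leq\rme^{S+2}\}$.

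On $\Sigma\times T^2$ the form $a\,\mathrm{Re}\big(\varphi\wedge(\rmd x+\rmi\,\rmd y)\big)$ is symplectic off $\{w=0\}$. With $w=\rme^{s+\rmi z}$ it equals $a\,\rmd\beta_p$. So we can glue
\[
 X=\{s\leq S+2\}\cup\big(\Sigma\setminus\{|w|<\rme^{S+1}\}\big)\times T^2
\]
and obtain a near-symplectic form $\Omega$ on $X$.

As an oriented manifold, $X$ is the fibre sum of $X'$ and $\Sigma\times T^2$ along the symplectic tori $T$ and $\{w=0\}$. By \cite[Theorem 1.4]{gom95} it carries a symplectic form that agrees with that of $X'$ near $M$. This gives (2). The surfaces of Lemma \ref{lem:xprime}(2) persist in $X$, which gives (3). Products of circles in the cap show that $b_2^+\geq2$.

{\bf Step 5: Twisted circles.}
By Perutz \cite[Proposition 1.5 and Theorem 1.4]{per06}, one can create a pair of untwisted zero circles, and one can fuse any two given zero circles, by modifications inside balls. Fusing a twisted with an untwisted circle yields an untwisted one, by \cite[Theorem 1.8]{per06}. So each twisted circle can be traded for two untwisted ones. This can be done in the connected manifold $X\setminus K$.
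\end{proof}


\section{Holomorphic curves\label{sec:curves}}

We fix $(X,\Omega,\fs)$ as in Proposition \ref{prop:closing} and write
\[
 V_1=[-\varepsilon,\varepsilon]\times M\,,
 \qquad
 V_2=(-2\varepsilon,2\varepsilon)\times M\,.
\]
The aim of this section is to find holomorphic curves whose area and topology are bounded, however the almost complex structure is chosen on $V_1$.

\subsection{Existence\label{subsec:existence}}

We recall the setting of \cite[Sections 1.2 and 1.3]{ger22}. After a modification of $\Omega$ near its zero set, there is a small tubular neighbourhood $\NN$ of that set, disjoint from $\overline V$, such that $X_0=X\setminus\NN$ has concave contact type boundary $Y$, with a non-degenerate contact form $\lambda_Y$. Let $\overline X_0$ be the completion by $(-\infty,0]\times Y$, and extend $\Omega$ by $\rmd(\rme^s\lambda_Y)$.

Admissible almost complex structures $J$ are $\Omega$-compatible. On the end they are translation invariant, preserve $\ker\lambda_Y$ and send $\partial_s$ to the Reeb field. A $J$-holomorphic {\bf current} is a finite sum, with positive integer multiplicities, of connected somewhere injective curves whose punctures are asymptotic to Reeb orbits. A curve is {\bf special} if its Fredholm index $\ind$ and its ECH index $I$ vanish, and it is an embedded torus or an embedded plane asymptotic to a simple elliptic orbit.

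Let $\fs_\Omega$ be the canonical spin$^c$ structure of $(X_0,\Omega)$, and let $A\in H_2(X_0,Y;\Z)$ be Poincar\'e dual to $\fs-\fs_\Omega$. We use the following consequence of Gerig's theorem that the near-symplectic Gromov invariant equals the Seiberg--Witten invariant modulo $2$. See \cite[Sections 1.3 and 1.4]{ger22} and \cite[Proposition 3.16]{ger20}.

\begin{thm}[Gerig]\label{thm:gerig}
Assume that the Seiberg--Witten moduli space of $\fs$ has dimension zero, that the invariant of $\fs$ is odd, and that $A\cdot B\geq-1$ for every symplectic sphere $B\subset X_0$ of square $-1$. Then for generic admissible $J$ there is a $J$-holomorphic current $\CC$ in the class $A$ with $I(\CC)=0$, all of whose multiply covered components are special.
\end{thm}

The first two assumptions hold by Proposition \ref{prop:closing}(2) and \cite{tau94}. For the third, recall that in a closed symplectic $4$-manifold with $b_2^+\geq2$ every smoothly embedded sphere of square $-1$ is homologous, up to sign, to a symplectic one \cite{li99}. So $c_1(\fs)\cdot B=\pm1$. On the other hand,
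\[
 c_1(\fs)\cdot B=c_1(\fs_\Omega)\cdot B+2A\cdot B=1+2A\cdot B\,.
\]
Thus $A\cdot B\in\{0,-1\}$.

By Stokes' theorem the energy $E=\int_\CC\Omega$ depends only on $A$. It bounds the integral of $\lambda_Y$ over each slice $\CC\cap(\{s\}\times Y)$, the total period of the asymptotic orbits, and the integral of $\rmd\lambda_Y$ over the part of $\CC$ in the end. Moreover, by Section \ref{subsec:spinc}, every regular slice $\CC\cap(\{t\}\times M)$ represents, up to a sign convention, the class
\begin{equation}\label{eq:gamma}
 \Gamma=\PD\big(\fs(\FF)-\fs(\omega)\big)\in H_1(M;\Z)\,.
\end{equation}

Fix an admissible $J_*$. Let $\JJ$ be the set of admissible $J$ that lie in a fixed small $C^\infty$-neighbourhood of $J_*$ outside $V_1$. There is no restriction on $V_1$. We write $O(1)$ for quantities that are bounded independently of $J\in\JJ$ and of $\CC$. The monotonicity lemma \cite{hum97} provides $r,\hbar>0$ with the following property.
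\begin{itemize}
\item[(M)] For $J\in\JJ$, a non-constant $J$-holomorphic curve through a point of $X_0\setminus V_2$, proper in the $r$-ball about that point, has energy at least $\hbar$ in this ball. These balls are disjoint from $V_1$.
\end{itemize}

\subsection{The cylindrical end\label{subsec:end}}

\begin{lem}\label{lem:end}
Let $L\subset Y$ be compact and disjoint from all closed Reeb orbits of period at most $E$. Then the part of $\CC$ in $(-\infty,0]\times L$ has area $O(1)$ with respect to $\rmd s\wedge\lambda_Y+\rmd\lambda_Y$.
\end{lem}

\begin{proof}
Let $\pi_Y$ be the projection onto $\ker\lambda_Y$ along the Reeb field. We use the norm on $\ker\lambda_Y$ given by $\rmd\lambda_Y$ and $J$; these norms are uniformly equivalent for $J\in\JJ$. For a loop $\gamma$ in $Y$ with $\lambda_Y(\dot\gamma)>0$ put
\[
 \ell=\int\lambda_Y(\dot\gamma)\,,\qquad
 h=\int|\pi_Y\dot\gamma|\,,\qquad
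 q=\int\frac{|\pi_Y\dot\gamma|^2}{\lambda_Y(\dot\gamma)}\,.
\]
Then $h^2\leq\ell q$.

There is a constant $C_0$ such that $\ell\leq C_0h$ whenever $\ell\leq E$ and $\gamma$ meets $L$. Otherwise we find such loops with $h/\ell\ra0$. If $\ell\ra0$, a subsequence lies in a flow box in which the Reeb field is $\partial_z$, and $0=\int_\gamma\rmd z=\ell+O(h)$ is a contradiction. If not, a subsequence converges to a closed Reeb orbit of period at most $E$ that meets $L$, again a contradiction. So these loops satisfy $\ell\leq C_0^2q$.

A regular slice of $\CC$ consists of loops $\gamma$ with $\lambda_Y(\dot\gamma)>0$ and $\ell\leq E$. Evaluating on the basis $(-J\dot\gamma,\dot\gamma)$ shows that along such a loop
\[
 \rmd\lambda_Y=\frac{|\pi_Y\dot\gamma|^2}{\lambda_Y(\dot\gamma)^2}\,\rmd s\wedge\lambda_Y
\]
on the tangent planes of $\CC$. Summing $\ell\leq C_0^2q$ over the loops that meet $L$ and integrating over $s$, we bound the integral of $\rmd s\wedge\lambda_Y$ over the part of $\CC$ in $(-\infty,0]\times L$ by $C_0^2E$. The integral of $\rmd\lambda_Y$ is at most $E$.
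\end{proof}

\subsection{Bounding the topology\label{subsec:topology}}

For a component $C$ of $\CC$ let $\chi(C)$ be the Euler characteristic of its punctured domain.

\begin{prop}\label{prop:topology}
There is $N_0$ such that $\chi(C)\geq-N_0$ for all $J\in\JJ$, all currents $\CC$ as in Theorem \ref{thm:gerig}, and all components $C$ of $\CC$.
\end{prop}

\begin{proof}
Fix a trivialisation $\tau$ of $\ker\lambda_Y$ over the finitely many simple Reeb orbits of period at most $E$. The number of ends of $\CC$ and their multiplicities are $O(1)$, hence so are all Conley--Zehnder terms. In the notation of \cite{hut09} the indices of the curves and subcurrents of $\CC$ therefore read
\[
 \ind=-\chi+2c_\tau+O(1)\,,\qquad I=c_\tau+Q_\tau+O(1)\,,
\]
with no error term for closed curves.

{\bf Step 1:} $c_\tau(\CC)=O(1)$.
Choose a unitary connection on the determinant line of $(T\overline X_0,J_*)$ that is pulled back from $Y$ on the end, and is the trivial connection of $\tau$ near the above orbits. Its Chern form $\kappa$ satisfies $c_\tau(\CC)=\int_\CC\kappa$.

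By Proposition \ref{prop:closing}(3) and $H^2(\NN;\R)=0$, there is a closed $2$-form $b$ on $X$ that equals $\kappa$ on $V_2$ and vanishes near $\overline\NN$. Extend $b|_{X_0}$ by zero over the end. Then $\int_\CC b$ depends only on $A$. The form $\kappa-b$ vanishes on $V_2$, so its integral over $\CC\cap X_0$ is bounded by a fixed multiple of $E$. Its integral over the part of $\CC$ in the end is $O(1)$ by Lemma \ref{lem:end}.

{\bf Step 2:} The total Euler characteristic.
Write $\CC=\CC'+\sum_id_iS_i$, where the $S_i$ are the special components. All multiplicities in $\CC'$ equal one. A special torus has $c_\tau=Q_\tau=0$. A special plane has $c_\tau,Q_\tau=O(1)$, and the total multiplicity of the planes is $O(1)$. Hence
\[
 c_\tau(\CC')=O(1)\qquad\text{and}\qquad\sum_iI(d_iS_i)=O(1)\,.
\]
By \cite[Theorem 5.1]{hut09} the ECH index is superadditive on currents without common components. By \cite[Theorem 4.15]{hut09} we have $\ind\leq I$ in the absence of multiple covers. Therefore
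\[
 \ind(\CC')\leq I(\CC')\leq I(\CC)-\sum_iI(d_iS_i)=O(1)\,.
\]
So $-\chi(\CC')$ is bounded from above.

{\bf Step 3:} Single components.
It remains to bound the number of components with $\chi>0$. The number of planes is $O(1)$. A holomorphic sphere cannot lie in $V$, because $\pi_2M=0$. It cannot lie in the end, where $\Omega$ is exact. So it meets $X_0\setminus V_2$, and by (M) there are at most $E/\hbar$ spheres.
\end{proof}


\section{Stretching the neck\label{sec:neck}}

We now prove Theorem \ref{thm:homology}. Let $G\subset H_1(M;\Z)$ be the subgroup generated by the closed characteristics. Throughout this section we assume, for a contradiction, that the class $\Gamma$ in \eqref{eq:gamma} does not lie in $G$.

\subsection{Slices\label{subsec:slices}}

On $V$ we have $\Omega=\rmd t\wedge\lambda+\omega_t$ with $\omega_t=\omega+t\,\rmd\lambda$. Let $R_t$ span $\ker\omega_t$, with $\lambda(R_t)=1$. Let $\pi_t$ be the projection of $TM$ onto $\xi=\ker\lambda$ along $R_t$. Fix a complex structure on the oriented plane bundle $\xi$. We may assume that on $V$ the structure $J_*$ restricts to it and sends $\partial_t$ to $R_t$.

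For $k\in\N$ choose a positive function $f_k(t)$ that equals $k^2$ for $|t|\leq\varepsilon/2$ and $1$ for $|t|\geq\varepsilon$. Define $J_k$ by changing $J_*$ on $V_1$ to
\[
 J_k\partial_t=f_kR_t\,,\qquad J_k|_\xi=J_*|_\xi\,.
\]
Then $J_k\in\JJ$. For $|t|\leq\varepsilon/2$ the associated metric is
\[
 g_k=k^2\rmd t^2+k^{-2}\lambda^2+|\pi_t\,\cdot\,|^2\,.
\]
Choose a generic $J_k'\in\JJ$ so close to $J_k$ that its metric is at least $g_k/2$ on $V$. Let $\CC_k$ be a current for $J_k'$ as in Theorem \ref{thm:gerig}.

The homology class of the regular slices of a component of $\CC_k$ does not depend on $t$. By \eqref{eq:gamma} there is a component $C_k$ for which this class is not in $G$. Hence every regular slice $C_k^t$, the preimage of $\{t\}\times M$ in the domain of $C_k$, contains a loop whose class is not in $G$.

The $g_k$-area of $C_k$ in $V$ is at most $2E$, and $|\rmd t|_{g_k}=1/k$ for $|t|\leq\varepsilon/2$. The co-area formula gives
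\begin{equation}\label{eq:coarea}
 \int_{-\varepsilon/2}^{\varepsilon/2}
 \left(\int_{C_k^t}\sqrt{\lambda(\dot\gamma)^2+k^2|\pi_t\dot\gamma|^2}\right)\rmd t\leq2E\,.
\end{equation}
For $j\geq1$ let $I_j=(2^{-j-1}\varepsilon,2^{-j}\varepsilon)$. Choose a regular value $t_{jk}\in I_j$ at which the inner integral is at most $4E/|I_j|$. In that slice choose a loop $\gamma_{jk}$ whose class is not in $G$.

For fixed $j$ the loops $\gamma_{jk}$ have bounded length in $M$, and $\int|\pi_{t_{jk}}\dot\gamma_{jk}|\ra0$ as $k\ra\infty$. Parametrise them with constant speed and pass to a diagonal subsequence. Then, for every $j$, we have $t_{jk}\ra t_j\in\overline{I_j}$, and $\gamma_{jk}$ converges uniformly to a Lipschitz loop $\gamma_j$. The derivatives converge weakly, so $\pi_{t_j}\dot\gamma_j=0$ almost everywhere.

Thus $\gamma_j$ is a loop in a leaf of $\ker\omega_{t_j}$. Its class is not in $G$, so it is not null-homotopic and the leaf is a circle. Within this leaf, $\gamma_j$ or its reverse is homotopic to a periodic orbit $x_j$ of $R_{t_j}$, possibly iterated, of period $T_j>0$. We regard $x_j$ as a loop in $\{t_j\}\times M$. We have shown:

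\begin{lem}\label{lem:slices}
The class of $x_j$ is not in $G$. Up to orientation, $\gamma_{jk}$ is joined to $x_j$ by a Lipschitz homotopy in $V$ whose $\Omega$-area tends to zero as $k\ra\infty$.
\end{lem}

Indeed, one uses short geodesics from $\gamma_{jk}$ to $\gamma_j$, and then the homotopy in the leaf, which has area zero.

\subsection{Annuli\label{subsec:annuli}}

For fixed $k$ the loops $\gamma_{jk}$ are disjoint embedded circles in the domain of $C_k$. We call two of them {\bf parallel} if they bound a compact annulus in the domain that is mapped into $V_2$.

\begin{lem}\label{lem:parallel}
There is $N$, independent of $k$, such that among any $N+1$ of the loops $\gamma_{jk}$, $j\geq1$, two are parallel.
\end{lem}

\begin{proof}
Cut the domain along $m\geq2$ of the loops, no two of which are parallel. Each of the resulting connected pieces $P$ has $b(P)$ boundary circles, where $1\leq b(P)\leq2-\chi(P)$.

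A piece that is not mapped into $V_2$ meets $\partial V_2$. By (M) there are at most $E/\hbar$ such pieces. They have $\chi(P)\leq1$, so $b(P)\leq4-3\chi(P)$.

A piece that is mapped into $V_2$ is compact. It is not a disc, because the loops are non-zero in $H_1(M;\Z)$. It is not an annulus: its boundary circles would either be two parallel loops, or be the two sides of one loop, which forces $m=1$. Hence $\chi(P)\leq-1$ and $b(P)\leq-3\chi(P)$.

Summing over all pieces and using Proposition \ref{prop:topology}, we get
\[
 2m\leq4E/\hbar-3\chi(C_k)\leq4E/\hbar+3N_0\,.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:homotopy}
There is an index $i$ such that, for infinitely many $j$, the loop $x_i$ or its reverse is joined to $x_j$ by a Lipschitz homotopy in $V$ of $\Omega$-area at most $E+1$ in absolute value.
\end{lem}

\begin{proof}
Pass to a further diagonal subsequence such that, for each pair $i\neq j$, the loops $\gamma_{ik}$ and $\gamma_{jk}$ are parallel either for all large $k$ or for no large $k$. In the first case call $i$ and $j$ adjacent. By Lemma \ref{lem:parallel}, a maximal set of pairwise non-adjacent indices is finite. Every other index is adjacent to one of its elements. So some $i$ is adjacent to infinitely many $j$.

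For such $j$ take $k$ large. The annulus between $\gamma_{ik}$ and $\gamma_{jk}$ is part of $C_k$, so its $\Omega$-area is between $0$ and $E$. Concatenate it with the homotopies of Lemma \ref{lem:slices}.
\end{proof}

\subsection{A period bound\label{subsec:period}}

This is the only point in the proof of Theorem \ref{thm:homology} where \eqref{eq:vc} enters.

\begin{proof}[{\bf Proof of Theorem \ref{thm:homology}}]
On the universal cover of $V$ the form $\Lambda=\alpha+t\lambda$ is a primitive of $\Omega$. It is bounded, say by $C_1$. Since $R_t\ra R$ uniformly as $t\ra0$, we have $\Lambda(R_t)\geq c/2$ for small $|t|$.

Take $i$ and a large $j$ as in Lemma \ref{lem:homotopy}. Lift the homotopy, a map on $[0,1]\times\R/\Z$, to a map from $[0,1]\times\R$ to the universal cover. Apply Stokes' theorem on $[0,1]\times[0,\nu]$ for $\nu\in\N$. The $\Omega$-area is at most $\nu(E+1)$ in absolute value. The two sides $[0,1]\times\{0\}$ and $[0,1]\times\{\nu\}$ are lifts of one path, whose length $l$ does not depend on $\nu$. Hence
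\[
 \frac c2\,\nu T_j\leq\nu(E+1)+\nu C_1\length(x_i)+2C_1l\,.
\]
Dividing by $\nu$ and letting $\nu\ra\infty$ bounds $T_j$ independently of $j$.

The periods $T_j$ are also bounded away from zero, as the $x_j$ are not null-homotopic. Since $t_j\ra0$, a subsequence of the $x_j$ converges to a periodic orbit $x$ of $R$. The class of $x$ lies in $G$ by definition, and it equals the class of $x_j$ for large $j$ in the subsequence. This contradicts Lemma \ref{lem:slices}. So $\Gamma\in G$.
\end{proof}

\begin{rem}
Let $\omega$ be any odd-symplectic form on $M$ with $\fs(\omega)\neq\fs(\FF)$. Run Section \ref{subsec:slices} with $G=0$ and apply Fatou's lemma to \eqref{eq:coarea}. It follows that $\omega+t\,\rmd\lambda$ has a closed characteristic for almost all small $t$. The horocycle flow shows that the level $t=0$ can be an exception.
\end{rem}


\section{Closed characteristics\label{sec:closed}}

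Theorem \ref{thm:homology} gives an orbit as soon as $M$ has two taut foliations with different spin$^c$ structures. We produce these on a finite cover and deduce Theorem \ref{thm:main}. For the consequences of geometrisation used below, including residual finiteness of $\pi_1M$, we refer to \cite{afw15}.

\subsection{Two taut foliations\label{subsec:foliations}}

\begin{prop}\label{prop:two}
Let $M$ be a closed orientable aspherical $3$-manifold whose fundamental group is not virtually solvable. Then a finite cover of $M$ carries smooth co-oriented taut foliations $\FF_\pm$ with $\fs(\FF_+)\neq\fs(\FF_-)$.
\end{prop}

\begin{proof}
If $M$ is hyperbolic or has a hyperbolic piece, then a finite cover fibres over the circle, by Agol \cite{ago13} and Przytycki--Wise \cite{pw18}. The fibre has genus at least two, so the fibration has non-zero Euler class. Take the fibration with its two co-orientations.

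Otherwise $M$ is Seifert fibred over a hyperbolic orbifold or is a non-geometric graph manifold. Then a finite cover can be cut along a non-empty family of incompressible tori into pieces $S^1\times\Sigma_v$, where each $\Sigma_v$ is orientable of genus at least two. In the Seifert case, pass to a circle bundle over a surface of genus at least three and cut along one non-separating vertical torus. In the other case see \cite[Lemma 2.1]{kl98}. This property passes to further finite covers.

{\bf Step 1: The cover.}
In each piece choose a vertical torus over a non-separating curve of $\Sigma_v$. Pass to the double cover dual to the union of these tori. Each piece has connected preimage, and each cutting torus has two lifts. So no cutting torus separates. This persists in further finite covers.

Let $h\in\pi_1$ be the fibre of one piece. Choose a homomorphism $\varrho$ to a finite group with $\varrho(h)\neq1$, and pass to the cover that belongs to $\varrho^{-1}\langle\varrho(h)\rangle$. There $h$ is still the fibre of a piece $S^1\times\Sigma_v$, and it is non-zero in integral homology.

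Choose a pair of pants $P$ in the interior of $\Sigma_v$ with connected complement, and add the three tori over $\partial P$ to the cutting tori. Still no cutting torus separates. By Robbins' theorem \cite{rob39} the dual graph can be oriented so that every edge lies on a directed cycle. This co-orients the tori.

{\bf Step 2: The foliations.}
Near each cutting torus choose a normal coordinate $r$ that increases along the co-orientation and is constant on the fibres of the adjacent pieces. On a piece with fibre coordinate $\phi$ put
\[
 \theta=f\,\rmd\phi+\vartheta\,.
\]
Here $f=1$ and $\vartheta=0$ outside the collars. On the collars, $f=f(r)$ is positive for $r\neq0$ and flat at $r=0$, and $\vartheta=\zeta(r)\,\rmd r$ with a cut-off function $\zeta$ that equals $1$ near $r=0$. These forms fit together to a smooth, nowhere vanishing and integrable form $\theta_+$. Let $\theta_-$ be the form obtained by replacing $\rmd\phi$ with $-\rmd\phi$ on $S^1\times P$.

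Both foliations $\FF_\pm=\ker\theta_\pm$ are taut. The leaves inside a piece meet the fibres, which are closed transversals. For a torus leaf, follow a directed cycle through the corresponding edge. Any two interior points of a piece are joined by a positive transversal that winds quickly around the fibres, so the cycle yields a closed transversal.

{\bf Step 3: The difference.}
Since $\chi(P)=-1$, we can change $\vartheta$ in the interior of $P$ so that it has exactly one zero $z_0$, which is non-degenerate. As $f>0$ there, this changes $\theta_\pm$ by homotopies through nowhere vanishing forms. The new forms agree outside $S^1\times P$. They point in opposite directions exactly along $S^1\times\{z_0\}$, and this circle is cut out transversely. Thus $\fs(\FF_+)-\fs(\FF_-)=\pm\PD(h)\neq0$.
\end{proof}

\subsection{The existence theorem\label{subsec:proofmain}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
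Closed characteristics of a finite cover project to closed characteristics. The projection is finite-to-one and preserves contractibility and non-contractibility. So we may pass to finite covers freely, and we assume that $M$ is orientable.

If $\pi_1M$ is virtually solvable, it is amenable. Then Lemma \ref{lem:amenable} and \cite{tau07} give a closed characteristic. If $\pi_1M$ is finite, this characteristic is contractible.

Suppose that $\pi_2M\neq0$. If $\omega$ is the differential of a contact form, there is a contractible closed characteristic by \cite{hof93}. If not, \cite[Theorem 1.1(2)]{bwz} provides one whenever there is a $C^3$-bounded primitive satisfying \eqref{eq:vc}, and Theorem \ref{thm:smooth} supplies such a primitive. This proves (1).

In case (2) pass to the cover of Proposition \ref{prop:two}. By Theorem \ref{thm:homology}, the subgroup generated by the closed characteristics contains the non-zero class $\PD\big(\fs(\FF_+)-\fs(\FF_-)\big)$. So some closed characteristic is not null-homotopic. Neither are its iterates, because $\pi_1M$ is torsion-free. This proves (2), and with it the existence statement in all cases.

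For (3) we use a counting argument in the spirit of \cite{oo08}. By \cite{ago13} we may assume that $\pi_1M$ maps onto a free group $F$ of rank at least two. Suppose that there are only $m$ non-contractible closed characteristics, and let $w_1,\dots,w_m\in F$ represent their images. Choose a finite quotient $Q$ of $F$ in which each non-trivial $w_i$ has order greater than $m$. Let $F'$ be the kernel and $\widehat M\ra M$ the corresponding cover.

The group $\pi_1\widehat M$ maps onto $F'$, which is free of rank greater than $|Q|$. A closed characteristic with $w_i\neq1$ has at most $|Q|/(m+1)$ lifts. So fewer than $|Q|$ closed characteristics of $\widehat M$ have non-trivial image in $F'$. Hence there is a class $0\neq\upsilon\in H^1(\widehat M;\Z)$ that vanishes on all closed characteristics.

Let $S$ be a Thurston norm minimising surface dual to $\upsilon$, with no null-homologous union of components. As $\widehat M$ is hyperbolic, $S$ has no sphere or torus components. By Gabai \cite[Theorem 5.5]{gab83}, $S$ is a union of leaves of a smooth co-oriented taut foliation $\FF$. Its Euler class $e(\FF)$ satisfies
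\[
 \upsilon\big(\PD e(\FF)\big)=\pm\chi(S)\neq0\,.
\]
But Theorem \ref{thm:homology}, applied to both co-orientations of $\FF$, shows that $\PD e(\FF)$ is an integral combination of closed characteristics. This is a contradiction.
\end{proof}


\end{document}
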